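# Uniqueness for the Vlasov–Poisson system in arbitrary smooth bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness and stability of weak solutions with bounded density for the three-dimensional Vlasov–Poisson system in a bounded domain with absorbing or inflow boundary conditions. The problem is therefore globally well posed. We assume no convexity, no sign condition on the field at the wall, and no regularity or compatibility of the data. For diffusely reflecting walls we prove uniqueness and local existence. The proof uses an auxiliary test function, as does the method that Weigant–Papin and Noisette–Sueur developed for the 2D Euler equation with sources and sinks.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with outer normal $n$, and let $D=\Omega\times\mathbb R^3$. Set $\gamma_\pm=\{(y,v)\in\partial D:\pm v\cdot n(y)>0\}$ and $d\gamma=|v\cdot n|\,dS\,dv$. For finitely many species with masses $m_i>0$ and charges $q_i\in\mathbb R$, consider
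$$
\begin{gathered}
\partial_tf_i+v\cdot\nabla_xf_i+\frac{q_i}{m_i}E\cdot\nabla_vf_i=0,\qquad E=E_0-\sigma\nabla U,\\
-\Delta U=\rho:=\sum_iq_i\rho_i,\qquad \rho_i=\int f_i\,dv,\qquad U|_{\partial\Omega}=0 .
\end{gathered}\tag{1.1}
$$
Here $\sigma=\pm1$, and $E_0$ is a given field, Lipschitz in $(t,x)$. The initial and boundary conditions are
$$
f_i(0)=f_i^0,\qquad f_i=g_i+\mu_i(y,|v|)\,J[f_i]\ \text{ on }\gamma_-,\qquad J[f]=\int_{v\cdot n>0}f\,v\cdot n\,dv. \tag{1.2}
$$
The case $\mu_i=0$ is the *inflow* condition, called *absorbing* if also $g_i=0$. A wall Maxwellian $\mu_i$ gives *diffuse reflection*.

Put $w=\langle v\rangle^{-k}$. We assume that the data are measurable and that, on each bounded time interval,
$$0\le f_i^0\le Aw,\qquad 0\le g_i\le Aw. \tag{1.3}$$
A *solution* on $[0,T]$ is a family of bounded functions $f_i\ge0$, with bounded densities $\rho_i$, that satisfies (1.1) in distributions and (1.2) in the sense of traces (§2.2).

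### Previous results

In the whole space, global classical solutions are due to Pfaffelmoser [Pf] and Lions–Perthame [LP]. Loeper [Lo] proved uniqueness for bounded density; see also [Mio, Ia].

In general domains, weak solutions have been known since the 1990s [Al, BA, We]. Bostan [Bo] constructed weak solutions with bounded electric field in three dimensions. To my knowledge, for solutions that reach the wall, uniqueness was known only in two situations.

- **One space dimension.** Guo [G2] treats $BV$ solutions, and Badsi–Grosse [BG] recently extended this to a floating wall potential.
- **Convex domains in which the force at the wall does not point inward.** This covers the half-space [G1], absorbing walls [Hw, HPS], and specular walls [HV, CI]. It also covers diffuse walls for the Vlasov–Poisson–Boltzmann system [CKL, Ca].

The second group of results propagates derivatives of $f$. Without convexity or the sign condition, grazing trajectories enter the interior, and $f$ can become discontinuous at once, even for smooth data. A strict sign condition also cannot hold for ions and electrons together. Huang–Pausader–Suzuki [HPS] discuss the grazing obstruction and list non-convex walls among their open problems.

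### New results

**Theorem 1 (inflow or absorbing walls).** *Let $\Omega$ be any bounded $C^{2,\alpha}$ domain, let $\mu_i=0$, and assume (1.3).*

*(a) If $k>3$, there is at most one solution on $[0,T]$. More generally, let $f,f'$ be two solutions whose data satisfy (1.3) and*
$$0<\delta:=\sum_i\Big(\|f_i^0-f_i'^{\,0}\|_{L^1(D)}+\|g_i-g_i'\|_{L^1(dt\,d\gamma)}\Big)\le e^{-3}.$$
*Then, with $C$ depending on the solutions only through $A$ and their density bounds,*
$$\sup_{t\le T}\|E(t)-E'(t)\|_{L^\infty}\le C\delta^{1/3}e^{C\sqrt{\log(1/\delta)}} .$$
*For each $\psi\in C_c^1(D)$, the same bound holds for $|\int(f_i-f_i')(t)\psi|$, up to a factor depending on $\psi$.*

*(b) If $k>6$, the unique solution exists for all time, and $f_i\le C_Tw$ on each $[0,T]$.*

**Theorem 2 (diffuse walls).** *Let $\Omega$ be any smooth bounded domain. Assume (1.3) with $k>4$, and let $\mu_i\ge0$ satisfy $\mu_i+|\nabla_y\mu_i|\le A\langle v\rangle^{-k-2}$. On any interval $[0,T]$ there is at most one solution with $f_i/w$ bounded. Such a solution exists for small $T$.*

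The contribution is uniqueness and stability. The existence proof in Theorem 1(b) follows Bostan's idea and is included for completeness. Specular reflection, and global existence for diffuse walls, are not treated.

### Method

For the 2D Euler equation with sources and sinks, the energy estimate for the difference of two solutions has a bad boundary term. Weigant–Papin [WP] and Noisette–Sueur [NS] test the difference against an auxiliary function that vanishes on the outflow boundary, where the trace is unknown. It need not vanish on the inflow boundary, where the two solutions agree. This yields a second functional that compensates the bad term. A Rellich identity with an extension $N$ of the normal controls the remainder, and Yudovich's logarithmic argument concludes.

The auxiliary function of [NS] is harmonic, and the proof uses that inflow and outflow occur on different boundary components. In phase space, $\gamma_+$ and $\gamma_-$ always touch. We work in $W^{1,1}$ rather than $H^1$. Our auxiliary function solves an obstacle problem along characteristics. Its estimate comes from adding the Rellich-type term $N\cdot\nabla_x\phi$ to $|\nabla_x\phi|$, which cancels the wall contribution exactly. No derivative of $f$ is estimated.

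The use of total variation at boundaries has precedents in [BLN, GKTT]. The $\sqrt{\log}$ scaling between $x$ and $v$ is familiar from the whole space, for instance from [Ia].

## 2. Preliminaries

Throughout, $0<\varepsilon\le e^{-1}$ and $L=\log(1/\varepsilon)$. We fix a smooth cutoff $0\le\theta\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Let $d(x)=\operatorname{dist}(x,\mathbb R^3\setminus\Omega)$. In a collar $0<d\le r_0$ we write $x=y-rn(y)$ with $y\in\partial\Omega$. There $d=r$, $\nabla d=-n(y)$ and $dx=(1+O(r))\,dS\,dr$.

### 2.1. The field

The Dirichlet Green function satisfies
$$|\nabla_xG|\le C|x-y|^{-2},\qquad |\nabla_x^2G|+|\nabla_x\nabla_yG|\le C|x-y|^{-3}. \tag{2.1}$$
These standard bounds follow from $0\le G\le(4\pi|x-y|)^{-1}$ and Schauder estimates at scale $|x-y|$, applied to $G(\cdot,y)$ and then to $\nabla_yG(\cdot,y)$.

Call a field $F(t,x)$ *admissible* if it is bounded, log-Lipschitz in $x$ uniformly in $t$, and belongs to $L^\infty_tH^1(\Omega)$. By (2.1) and elliptic regularity, the field of a solution is admissible. We extend $F$ to $\mathbb R^3$ by nearest-point projection and a cutoff, preserving its supremum. Its mollification $\bar F$ at scale $\varepsilon$ satisfies
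$$|\bar F|\le\|F\|_\infty,\qquad|\bar F-F|\le CL\varepsilon,\qquad|\nabla\bar F|\le CL. \tag{2.2}$$

For $x_0\in\Omega$ and a unit vector $\omega$, define
$$\Gamma(x)=\omega\cdot\nabla_{x_0}G(x_0,x)\,\big(1-\theta(|x-x_0|/\varepsilon)\big).$$
This function is Lipschitz and vanishes on $\partial\Omega$. By (2.1),
$$
\|\Gamma\|_1\le C,\quad\|\Gamma\|_\infty\le C\varepsilon^{-2},\quad\|\nabla\Gamma\|_1\le CL,\quad
\Big|\omega\cdot\nabla U(x_0)-\int\rho\,\Gamma\Big|\le C\varepsilon\|\rho\|_\infty. \tag{2.3}
$$

If $f_i\le Cw$ with $k>4$, then $j=\sum q_i\int vf_i\,dv$ is bounded and $\partial_t\rho+\operatorname{div}j=0$. Testing with $\Gamma$ for $\varepsilon=|t-t'|$ shows that $E$ is then also log-Lipschitz in time.

### 2.2. Traces

Write $\mathcal T_F=\partial_t+v\cdot\nabla_x+F\cdot\nabla_v$. We use the following trace theorem of Mischler [Mis] and Boyer [By].

*Let $F$ be admissible and let $f$ be a bounded solution of $\mathcal T_Ff=0$ in $(0,T)\times D$. Then $f\in C([0,T];L^1_{\rm loc}(\bar D))$, and $f$ has a unique bounded trace on $\partial D$ such that*
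$$
\Big[\int_D\beta(f)\phi\Big]_{t_0}^{t_1}+\int_{t_0}^{t_1}\!\!\int_{\partial D}\beta(f)\phi\,v\cdot n=\int_{t_0}^{t_1}\!\!\int_D\beta(f)\,\mathcal T_F\phi \tag{2.4}
$$
*for all $\beta\in C^1$ and all compactly supported Lipschitz $\phi$ on $[0,T]\times\bar D$.*

This trace is *strong*: for every $R$,
$$
\lim_{\eta\to0}\frac1\eta\int_0^\eta\!\!\int_0^T\!\!\int_{\partial\Omega\times B_R}|f(t,y-rn,v)-f(t,y,v)|\,dS\,dv\,dt\,dr=0. \tag{2.5}
$$
Indeed, take $\phi=\zeta(t,y,v)(1-r/\eta)_+$ in (2.4). This shows that $\eta^{-1}\int_0^\eta\beta(f)\,dr$ converges weak-$*$ to $\beta(f|_{\partial D})$. The choices $\beta(s)=s$ and $\beta(s)=s^2$ give (2.5) with the integrand squared, which suffices.

Property (2.5) is preserved by smooth diffeomorphisms of $\bar D$, as one sees by approximating the trace by continuous functions.

### 2.3. Characteristics

For smooth $F$, the inflow problem is solved by following each characteristic $\dot X=V$, $\dot V=F(t,X)$ backward to the initial time or to the wall. The same rule gives the trace on $\gamma_+$, and null sets of data affect only null sets [Ba, BP].

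Suppose $|F|\le M$. We need two elementary facts.

First, if a characteristic stays in $\bar\Omega$ during $[t_0,t_1]$, then
$$|V(t_1)-V(t_0)|\le P:=3\sqrt{M\operatorname{diam}\Omega}. \tag{2.6}$$
This is Bostan's observation [Bo]. To prove it, let $s=(\operatorname{diam}\Omega/M)^{1/2}$. If $t_1-t_0\le s$, the claim is clear. Otherwise Taylor's formula gives $|V|\le s^{-1}\operatorname{diam}\Omega+Ms/2=P/2$ at both endpoints.

Second, if a characteristic leaves the wall and reaches $(y,v)\in\gamma_+$ after a time $s\le1$, then
$$v\cdot n(y)\le C_M\,s\,\langle v\rangle^2. \tag{2.7}$$
To see this, evaluate a $C^2$ defining function of $\Omega$ along the characteristic. Its derivative vanishes somewhere by Rolle's theorem, and its second derivative is bounded by $C_M\langle v\rangle^2$.

## 3. The auxiliary test function

In this section $k\ge0$ and $\lambda\ge1$. The field $\bar F$ is measurable in $t$ and smooth in $x\in\mathbb R^3$, with
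$$|\bar F|\le M,\qquad|\nabla_x\bar F|\le M\lambda^2 .$$
Write $\bar{\mathcal T}=\mathcal T_{\bar F}$. Let $Z(t;s,z)=(X,V)$ be its flow on $\mathbb R^6$, with $Z(s;s,z)=z$.

Fix $N\in C_c^1(\mathbb R^3;\mathbb R^3)$ with $|N|\le1$ and $N=-\nabla d$ in the collar. Put $\kappa=1+\|\operatorname{div}N\|_\infty$, $c_0=(k+1)M+1$, and
$$\mathcal N(\phi)=\int_{\mathbb R^6}w\,\big(\kappa|\phi|+|\nabla_x\phi|+\lambda|\nabla_v\phi|\big).$$

**Lemma 3.** *Let $\psi\ge0$ be Lipschitz, compactly supported, and zero outside $D$. Fix $t>0$ and $K\ge\max(\operatorname{Lip}\psi,\|\psi\|_\infty/r_0)$. For $0\le s\le t$ set*
$$\phi(s,z)=\min\Big\{\psi(Z(t;s,z)),\ \min_{s\le s'\le t}K\,d(X(s';s,z))\Big\}.$$
*Then $\phi$ is Lipschitz, vanishes outside $D$, and is supported in a compact set independent of $K$. Moreover $\phi(t)=\psi$, $0\le\phi\le\|\psi\|_\infty$, and*
$$0\le\bar{\mathcal T}\phi\le K(v\cdot\nabla d)_+\mathbf 1_{\{Kd\le\|\psi\|_\infty\}}\quad\text{a.e. in }(0,t)\times D, \tag{3.1}$$
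$$\mathcal N(\phi(s))\le e^{c_0\lambda(t-s)}\mathcal N(\psi). \tag{3.2}$$

Thus $\phi$ solves the dual equation except in a thin layer along the *incoming* boundary, and (3.2) is uniform in the thickness of that layer.

*Proof.* Writing $s'=s+\vartheta(t-s)$ with $\vartheta\in[0,1]$ exhibits $\phi$ as a minimum of uniformly locally Lipschitz functions. The assertions preceding (3.1) follow, since $\psi\le Kd$.

Along a fixed characteristic, $\phi$ equals $h(s)=\min\{c,\min_{[s,t]}a\}$, where $a(s)=Kd(X(s))$ and $c\le\|\psi\|_\infty$ is constant. The function $h$ is nondecreasing and is locally constant on $\{h<a\}$. On $\{h=a\}$ we have $a\le\|\psi\|_\infty$, and $h'=a'$ almost everywhere. The flow is locally bi-Lipschitz, so (3.1) follows.

For (3.2), consider two operations on compactly supported Lipschitz functions $\chi$ with $0\le\chi\le Kr_0$.

*Transport.* If $\chi$ is transported by the flow, then $(p_x,p_v)=(\nabla_x\chi,\nabla_v\chi)$ satisfies
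$$\dot p_x=-(\nabla_x\bar F)^Tp_v,\qquad \dot p_v=-p_x$$
along characteristics. Hence $|p_x|+\lambda|p_v|$ changes at exponential rate at most $(M+1)\lambda$. The weight $w$ changes at rate at most $kM$, and volume is preserved. Transport over a time $s$ therefore multiplies $\mathcal N$ by at most $e^{c_0\lambda s}$.

*Truncation.* We claim that
$$\mathcal N(\min\{\chi,Kd\})\le\mathcal N(\chi). \tag{3.3}$$
Since $w$ depends only on $v$, we have $\int w\operatorname{div}_x(N\chi)=0$. Adding this identity gives
$$
\mathcal N(\chi)=\int w\Big[(\kappa+\operatorname{div}N)\chi+\big(|\nabla_x\chi|+N\cdot\nabla_x\chi\big)+\lambda|\nabla_v\chi|\Big].
$$
All three terms are nonnegative. On $\{\chi\le Kd\}$, truncation leaves them unchanged almost everywhere. On $\{\chi>Kd\}$ it decreases the first term and makes the other two vanish. Indeed, there $d<r_0$, and the new gradient is $(-KN,0)$ inside $\Omega$ and $0$ outside. This proves (3.3).

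Now take a partition of $[s,t]$. Starting from $\psi$, alternate backward transport with truncation at the partition points. The result is given by the formula for $\phi(s)$ with $s'$ restricted to the partition, and it satisfies (3.2). As the mesh tends to zero, these functions converge uniformly to $\phi(s)$ with bounded Lipschitz constants. Lower semicontinuity of $\mathcal N$ finishes the proof. ∎

**Proposition 4.** *Let $u\in C([0,T];L^1_{\rm loc}(\bar D))$ be bounded and have a strong trace in the sense of (2.5). Suppose that, in distributions on $(0,T)\times D$,*
$$
\bar{\mathcal T}u=R_0+\operatorname{div}_xR_1+\operatorname{div}_vR_2,\qquad |R_0|+|R_1|+\lambda^{-1}|R_2|\le b(t)\,w. \tag{3.4}
$$
*Then every compactly supported Lipschitz $\psi$ vanishing outside $D$ satisfies*
$$
\Big|\int_Du(t)\psi\Big|\le2\|\psi\|_\infty\Big(\|u(0)\|_1+\int_0^t\!\!\int_{\gamma_-}|u|\,d\gamma\,ds\Big)+\mathcal N(\psi)\int_0^te^{c_0\lambda(t-s)}b(s)\,ds .
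$$

*Proof.* Since $\mathcal N(\psi)=\mathcal N(\psi_+)+\mathcal N(\psi_-)$, it suffices to treat $\psi\ge0$, without the factor $2$. The function $\phi$ of Lemma 3 is a legitimate test function, because it is the $W^{1,1}$ limit of the functions $(\phi-\eta)_+$, which are supported away from $\partial D$. Thus
$$
\int u(t)\psi=\int u(0)\phi(0)+\int_0^t\!\!\int_Du\,\bar{\mathcal T}\phi+\int_0^t\!\!\int_D\big(R_0\phi-R_1\cdot\nabla_x\phi-R_2\cdot\nabla_v\phi\big).
$$
The last term is controlled by (3.2). By (3.1) and (2.5) with $\eta=\|\psi\|_\infty/K$,
$$
\limsup_{K\to\infty}\Big|\int_0^t\!\!\int_Du\,\bar{\mathcal T}\phi\Big|\le\|\psi\|_\infty\int_0^t\!\!\int_{\gamma_-}|u|\,d\gamma\,ds .\qquad∎
$$

If $|u|\le Cw$, a cutoff in $v$ extends the proposition to $\psi=\psi(x)$ when $k>3$. It also extends to $\psi$ affine in $v$ when $k>4$ and $u$ has zero initial and incoming data.

## 4. Proof of Theorem 1(a)

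Let $F,F'$ be admissible. Suppose $\mathcal T_Ff=\mathcal T_{F'}f'=0$ and $|f|,|f'|\le Cw$, with data at $L^1$ distance at most $\delta$. With $\bar F$ as in (2.2),
$$\bar{\mathcal T}(f-f')=\operatorname{div}_v\big[(\bar F-F)f-(\bar F-F')f'\big]. \tag{4.1}$$
Proposition 4 with $\lambda=\sqrt L$ gives
$$
\Big|\int(f-f')(t)\psi\Big|\le2\delta\|\psi\|_\infty+\frac{C\mathcal N(\psi)}{\lambda}\int_0^te^{c_0\lambda(t-s)}\big(\|(F-F')(s)\|_{L^\infty(\Omega)}+L\varepsilon\big)\,ds. \tag{4.2}
$$

**Lemma 5.** *For admissible $F$ and data satisfying (1.3), the linear inflow problem has exactly one bounded solution. With $P=3(\|F\|_\infty\operatorname{diam}\Omega)^{1/2}$, it satisfies*
$$0\le f\le A\langle(|v|-P)_+\rangle^{-k}. \tag{4.3}$$

*Proof.* For uniqueness, use (4.2) with $k=0$, $F=F'$ and $\delta=0$, and let $\varepsilon=e^{-\lambda^2}\to0$.

For existence, mollify $F$ in $(t,x)$. The solutions given by characteristics satisfy (4.3) by (2.6). Take weak-$*$ limits of these solutions and their traces in (2.4) with $\beta(s)=s$. ∎

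Now let $f,f'$ be solutions of (1.1)–(1.2). By Lemma 5, $f_i,f_i'\le Cw$. Set $\mathfrak e(t)=\|E(t)-E'(t)\|_\infty$.

Apply (4.2) to each species with $\psi=\Gamma(x)$. Since $k>3$, (2.3) gives $\mathcal N(\Gamma)\le CL=C\lambda^2$. Taking the supremum over $x_0$ and $\omega$, we obtain
$$
\mathfrak e(t)\le C\varepsilon+C\delta\varepsilon^{-2}+C\lambda\int_0^te^{c_0\lambda(t-s)}\big(\mathfrak e(s)+L\varepsilon\big)\,ds .
$$
Gronwall's lemma, applied to $e^{-c_0\lambda t}\mathfrak e(t)$, yields
$$\mathfrak e(t)\le C\,(L\varepsilon+\delta\varepsilon^{-2})\,e^{Ct\sqrt L}.$$

If $\delta=0$, let $\varepsilon=e^{-L}\to0$. Then $E=E'$, and Lemma 5 gives $f=f'$. If $\delta>0$, take $\varepsilon=\delta^{1/3}$. The bound on $f_i-f_i'$ then follows from (4.2). ∎

## 5. Existence

**Local existence, for both theorems.** Let $k>4$ and $0\le\mu_i\le Aw$. Consider first the linear problem with a smooth field $|F|\le M$ and incoming datum $g+\mu\Theta$, where $0\le\Theta\le J_0$.

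On $[0,T_0]$ with $T_0\le\min(1,1/M)$, velocities change by at most $1$. Using also (2.7), we get
$$
f\le C_1A(1+J_0)w,\qquad J[f]\le C_1A+C_1AJ_0\int_{0<v\cdot n\le C_MT_0\langle v\rangle^2}|v|\,w\,dv,
$$
where $C_1$ depends only on $k$. Choose $J_0=2C_1A$. Then choose $M$ to bound all forces $q_iE/m_i$ generated by functions obeying the first inequality. Finally choose $T_0$ so small that $J[f]\le J_0$.

For small $\eta>0$, modify (1.1)–(1.2) as follows. Replace $E$ by the space-time mollification of $E(t-\eta)$ at scale $\eta/2$, and replace $J[f_i]$ by $J[f_i](t-\eta)$. For negative times put $E=E(0)$ and $J=0$. This problem is solved by characteristics in steps of length $\eta/2$, and the bounds above persist up to $T_0$.

By §2.1 the fields are equicontinuous in $(t,x)$. Along a sequence $\eta\to0$ they converge uniformly, while the $f_i$ and their traces converge weak-$*$. Passing to the limit in (2.4) gives a solution with $f_i\le Cw$. The time $T_0$ depends on the data only through $A$ and $\|E_0\|_\infty$.

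**Proof of Theorem 1(b).** It suffices to bound $f_i/w$ a priori on bounded time intervals. The masses are bounded by (2.4), and $f_i\le A$.

Let $\mathcal E=\sum\frac{m_i}2\int|v|^2f_i$. The continuity equation gives $\frac{d}{dt}\frac12\|\nabla U\|_2^2=\int j\cdot\nabla U$. The incoming energy flux is bounded because $k>6$. Hence (2.4) gives
$$\mathcal E(t)+\frac\sigma2\|\nabla U(t)\|_2^2\le C+C\int_0^t\mathcal E^{1/2}\,ds.$$
The usual interpolation inequalities give
$$
\|\rho_i\|_{5/3}\le C\mathcal E^{3/5},\qquad\|\nabla U\|_2^2\le C\|\rho\|_1^{7/6}\|\rho\|_{5/3}^{5/6}\le C\mathcal E^{1/2}.
$$
So $\mathcal E$ is bounded for either sign of $\sigma$.

Let $M$ be the supremum of $|E|$ over a compact interval of existence. By (4.3), $\|\rho\|_\infty\le C(1+M)^{3/2}$. By (2.1),
$$M\le C+C\sup_t\|\rho\|_{5/3}^{5/9}\|\rho\|_\infty^{4/9}\le C(1+M)^{2/3}.$$
Thus $M\le C$, and (4.3) gives $f_i\le Cw$. ∎

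## 6. Uniqueness for diffuse walls

The incoming data of two solutions now differ by $\mu\Theta$, where $\Theta$ is the difference of their outgoing fluxes. We estimate $\Theta$ in a negative norm on the wall. This costs a second factor $L$, which we absorb by taking $\lambda$ of order $L$ instead of $\sqrt L$.

Let $f,f'$ be two solutions on $[0,T]$ with the same data and with $f_i,f'_i\le Cw$. Fix a species and drop its index. Its force $F=qE/m$ is log-Lipschitz in $(t,x)$. Extend $F$ constantly in time outside $[0,T]$ and mollify in both variables, so that (2.2) holds with $\nabla=\nabla_{t,x}$. Set
$$\lambda=BL,\qquad\Lambda=(c_0+1)\lambda,$$
where $B\ge1$ will be fixed later. We take $\varepsilon$ small depending on $B$, so that in particular $\Lambda\varepsilon\le1$ and $2/\Lambda\le r_0$. The constants $c_0$ and $C$ do not depend on $B$ or $\varepsilon$.

On $\Sigma=\mathbb R\times\partial\Omega$ define
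$$
\|\Theta\|=\operatorname{ess\,sup}e^{-\Lambda t}|\Theta|,\qquad |h|_0=\int_\Sigma e^{\Lambda t}|h|,\qquad|h|_1=\Lambda|h|_0+|\nabla_{t,y}h|_0,
$$
$$
[\Theta]=\sup\Big\{\Big|\int_\Sigma\Theta h\Big|:\ h\in C_c^\infty((-\infty,T)\times\partial\Omega),\ |h|_1\le1\Big\}.
$$
All functions $\Theta$ below are bounded and vanish for $t$ near $-\infty$. Note that $[\Theta]\le\|\Theta\|/\Lambda<\infty$.

Fix a finite atlas of $\partial\Omega$ with a partition of unity $\zeta_l$. Let $Q_rh$ be the sum of the mollifications of the $\zeta_lh$ at scale $r$, taken in the coordinates $(t,y)$. We use a kernel that moves supports into the past. For $r\le2/\Lambda$, the standard convolution estimates give
$$|Q_rh|_0\le C|h|_0,\qquad|\nabla_{t,y,r}Q_rh|_0+r|\nabla^2_{t,y,r}Q_rh|_0\le C|h|_1. \tag{6.1}$$

### Step 1. The emission operator

Let $S\Theta$ solve $\bar{\mathcal T}S\Theta=0$ with incoming datum $\mu\Theta$, and vanish for $t$ near $-\infty$. Put $\mathsf K\Theta=J[S\Theta]$.

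Let $s$ be the time since the characteristic through $(t,x,v)$ left the wall. The weight $\langle V\rangle^{-k-2}$ changes at a bounded exponential rate, so for small $\varepsilon$,
$$|S\Theta|\le C\|\Theta\|\,e^{\Lambda t}e^{-\Lambda s/2}\langle v\rangle^{-k-2}. \tag{6.2}$$
By (2.7) and dominated convergence,
$$\|\mathsf K\Theta\|\le\nu\|\Theta\|,\qquad\text{where }\nu\to0\text{ as }\varepsilon\to0. \tag{6.3}$$

### Step 2. The outgoing flux of an error term

Call $u$ an *$(a,\delta)$-error* if, for $t\le T$:

- $u$ is continuous in time with values in $L^1_{\rm loc}(\bar D)$ and vanishes for $t$ near $-\infty$;
- $u$ has a strong trace, which vanishes on $\gamma_-$;
- $|u|\le ae^{\Lambda t}w$, and (3.4) holds with $b=\delta e^{\Lambda t}$.

For such $u$, Proposition 4 gives
$$\Big|\int u(t)\psi\Big|\le\frac\delta\lambda e^{\Lambda t}\mathcal N(\psi). \tag{6.4}$$
We claim that also
$$\big[J[u]\big]\le C(a\varepsilon^2+\delta/B). \tag{6.5}$$

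Take $h$ as in the definition of $[\,\cdot\,]$, and extend it to $\Omega$ by
$$H(t,y-rn)=\theta(\Lambda r)\,Q_rh(t,y).$$
By (6.1), on each surface $\{d=r\}$ with $r\le2/\Lambda$,
$$|H|_0\le C/\Lambda,\qquad|\nabla_{t,x}H|_0\le C,\qquad|\nabla_{t,x}^2H|_0\le C/r.$$
Test (3.4) with $H\min(1,d/\eta)$ and let $\eta\to0$. The terms containing $R_0$ and $R_1$ are $O(\delta/\Lambda)$, and $R_2$ does not contribute. The strong trace gives
$$\int_\Sigma J[u]\,h=\iint u\,(\partial_tH+v\cdot\nabla_xH)+O(\delta/\Lambda).$$

Split the integrand with the cutoff $\theta(d/\varepsilon^2)$. The part near the wall contributes at most $Ca\varepsilon^2$. The other part is $\iint u\psi$, where
$$\psi=\big(1-\theta(d/\varepsilon^2)\big)(\partial_tH+v\cdot\nabla_xH).$$
Since $k>4$,
$$\int e^{\Lambda t}\mathcal N(\psi(t))\,dt\le C\int_{\varepsilon^2}^{2/\Lambda}\Big(\frac1r+\lambda\Big)dr\le CL .$$
Now (6.4) and $L/\lambda=1/B$ prove (6.5).

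### Step 3. Shifts along the wall

For each chart, fix two smooth compactly supported vector fields $Y_1,Y_2$ on $\mathbb R^3$. We take them tangent to $\partial\Omega$ and equal to the coordinate fields near $\operatorname{supp}\zeta_l$.

A *shift* is a map $\tau(t,y)=(t+s,\chi(y))$, where $|s|\le\varepsilon$ and $\chi$ is the time-one map of $Y=\xi_1Y_1+\xi_2Y_2$ with $|\xi|\le\varepsilon$.

Suppose that $h$ vanishes for $t>T$, that $\Lambda|h|_0\le a$, and that
$$\Big|\int h\,(\Theta\circ\tau-\Theta)\Big|\le a\varepsilon\|\Theta\|$$
for all $\Theta$ and all shifts. Then
$$\Big|\int h\,\Theta\Big|\le Ca\big([\Theta]+\varepsilon\|\Theta\|\big). \tag{6.6}$$
Indeed, by duality, translating $\zeta_lh$ by at most $\varepsilon$ in its chart changes it by at most $Ca\varepsilon$ in $|\cdot|_0$. Here the Jacobian and the factor $\zeta_l$ contribute only $C\varepsilon|h|_0$. Hence $|h-Q_\varepsilon h|_0\le Ca\varepsilon$ and $|Q_\varepsilon h|_1\le Ca$. The function $Q_\varepsilon h$ vanishes for $t\ge T$, so by density it can be paired with $[\Theta]$. This gives (6.6).

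### Step 4. Shifts almost commute with emission

Extend $n$ smoothly to $\mathbb R^3$. Let $n_Y=(Y\cdot\nabla)n$ and $\mathsf A=n_Y\otimes n-n\otimes n_Y$. This matrix is antisymmetric, and $\mathsf An=n_Y$ on $\partial\Omega$.

The time-one map of the field $(Y(x),\mathsf A(x)v)$ therefore has the form $(\chi(x),\mathsf O(x)v)$, where
$$
\mathsf O\in SO(3),\qquad\mathsf O(y)n(y)=n(\chi(y))\ \text{ on }\partial\Omega,\qquad\|\chi-\mathrm{id}\|_{C^2}+\|\mathsf O-I\|_{C^2}\le C\varepsilon .
$$
This map preserves $D$, $|v|$, and $v\cdot n$ on the wall. Define
$$p(t,x,v)=S\Theta\big(t+s,\chi(x),\mathsf O(x)v\big).$$
The incoming trace of $p$ is $\mu(\chi(y),|v|)\,\Theta\circ\tau$, and $J[p]=(\mathsf K\Theta)\circ\tau$.

By the chain rule, $p$ is transported by the field
$$
\tilde v=(D\chi)^{-1}\mathsf Ov,\qquad\tilde F=\mathsf O^T\big(\bar F(t+s,\chi)-(\tilde v\cdot\nabla\mathsf O)v\big).
$$
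With $W=(W_x,W_v)=(v-\tilde v,\bar F-\tilde F)$, this reads
$$\bar{\mathcal T}p=\operatorname{div}_{x,v}(Wp)-p\operatorname{div}_{x,v}W,$$
and
$$|W_x|+|\operatorname{div}_{x,v}W|\le C\varepsilon|v|,\qquad|W_v|\le C\varepsilon(L+|v|^2).$$

Let $p_1$ be defined like $S(\Theta\circ\tau)$, but with the profile $\mu(\chi(y),|v|)-\mu(y,|v|)$. As in (6.2), $|p_1|\le C\varepsilon\|\Theta\|e^{\Lambda t}w$. By (6.2) and $\lambda\ge L$, the function
$$u_\tau=p-S(\Theta\circ\tau)-p_1$$
is a $(C\|\Theta\|,C\varepsilon\|\Theta\|)$-error. We draw two consequences from the identity
$$S(\Theta\circ\tau-\Theta)=(p-S\Theta)-u_\tau-p_1. \tag{6.7}$$

*The flux.* Take $h$ as in the definition of $[\,\cdot\,]$. By §2.3, the functional $\Theta\mapsto\int h\,\mathsf K\Theta$ has a density $h^*$. This density vanishes for $t>T$, and $\Lambda|h^*|_0\le\nu$ by (6.3).

Apply $J$ to (6.7) and integrate against $h$. Moving the shift onto $h$ bounds the first term by $C\nu\varepsilon\|\Theta\|$. By (6.5), the second is at most $C(\varepsilon^2+\varepsilon/B)\|\Theta\|$. The third is at most $C\varepsilon\|\Theta\|/\Lambda$. Since $\varepsilon\le1/\Lambda\le1/B$, applying (6.6) to $h^*$ gives
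$$[\mathsf K\Theta]\le C(\nu+B^{-1})\big([\Theta]+\varepsilon\|\Theta\|\big). \tag{6.8}$$

*The field.* Fix $t\le T$. The functional $\Theta\mapsto\int_DS\Theta(t)\,\Gamma$ has a density that vanishes after time $t$. By (6.2), its $|\cdot|_0$ norm is at most $Ce^{\Lambda t}$.

Let $\varrho=\int S\Theta\,dv$. Then
$$
\Big|\int_D(p-S\Theta)(t)\,\Gamma\Big|=\Big|\int_\Omega\big(\varrho(t+s,\chi(x))-\varrho(t,x)\big)\Gamma\,dx\Big|\le C\varepsilon Le^{\Lambda t}\|\Theta\| .
$$
Here we moved the spatial shift onto $\Gamma$, used the continuity equation for the time shift, and applied (2.3). The other two terms of (6.7) obey the same bound, by (6.4) and the estimate on $p_1$. So (6.6) applies with $a=C\lambda e^{\Lambda t}$ and gives
$$\Big|\int_DS\Theta(t)\,\Gamma\Big|\le C\lambda e^{\Lambda t}\big([\Theta]+\varepsilon\|\Theta\|\big). \tag{6.9}$$

### Step 5. Conclusion

Take $\Theta=J[f]-J[f']$ on $[0,T]$ and $\Theta=0$ elsewhere, so that $\|\Theta\|\le C$. Put
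$$\mathfrak e_*=\sup_{0\le t\le T}e^{-\Lambda t}\|E(t)-E'(t)\|_\infty .$$
By (4.1), the function $u=f-f'-S\Theta$, extended by zero to $t<0$, is a $(C,\delta)$-error with
$$\delta=C(\mathfrak e_*+L\varepsilon)/\lambda .$$

For $t<T$ we have $\Theta=J[u]+\mathsf K\Theta$. For $B$ large and $\varepsilon$ small, the factor in (6.8) is at most $1/2$. Then (6.5) and (6.8) give
$$[\Theta]\le C(\varepsilon+\delta/B).$$

Now combine (2.3), (6.4) with $\psi=\Gamma$, and (6.9), and sum over the species:
$$
\mathfrak e_*\le C\varepsilon+C\delta/B+C\lambda(\varepsilon+\delta/B)\le C\lambda\varepsilon+\frac CB\,\mathfrak e_* .
$$
Fix $B$ large enough to absorb the last term. Then $\mathfrak e_*\le C\lambda\varepsilon$ and $[\Theta]\le C\varepsilon$.

Let $t_1=1/((c_0+1)B)$, so that $e^{\Lambda t}=\varepsilon^{-t/t_1}$. Letting $\varepsilon\to0$ shows that $E=E'$ and $\Theta=0$ for $t<\min(t_1,T)$. On this interval $f$ and $f'$ solve the same linear inflow problem, so they agree by Lemma 5.

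The time $t_1$ depends only on bounds that hold on all of $[0,T]$. Finitely many repetitions therefore give $f=f'$ on $[0,T]$. Together with §5, this proves Theorem 2. ∎
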